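\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\def\H{{\mathbb H}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Vol{{\mathrm{Vol}}}

\title[Facets of Coxeter polytopes]{Facets of hyperbolic Coxeter polytopes and quasi-arithmetic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two finiteness theorems valid for all hyperbolic Coxeter polytopes of finite volume and dimension at least $4$. A finite list of shapes accounts for all but an arbitrarily small proportion of the facets, and every Coxeter diagram contains a connected subdiagram of full rank from a fixed finite list. We deduce that quasi-arithmetic reflection groups in these dimensions have finitely many ambient groups. Unlike arithmetic ones, they form infinitely many commensurability classes: we show this in dimensions $3$ to $9$, with cocompact examples in dimensions $3$, $4$ and $5$. We also show that Bugaenko's $6$-polytope with $34$ facets is not essential.
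\end{abstract}

\tableofcontents

\section{Introduction}

This paper studies the extent to which hyperbolic Coxeter polytopes are made of finitely many pieces. All polytopes below have finite volume. We write $d$ for the dimension and $n$ for the number of facets. The \emph{star} of a facet is the subdiagram of the Coxeter diagram spanned by this facet and the facets adjacent to it. The weights of dotted edges are always part of a diagram, so the star determines the facet up to isometry.

\begin{thm}[Theorems~\ref{most}, \ref{list}, \ref{ambient} and~\ref{classes}]
Let $d\ge4$.
\begin{itemize}
\item[(A)] For every $\varepsilon>0$ there is a finite set of diagrams which contains the stars of at least $(1-\varepsilon)n$ facets of every Coxeter $d$-polytope with $n$ facets.
\item[(B)] There is a finite set of connected diagrams of signature $(d,1)$ such that the diagram of every Coxeter $d$-polytope contains one of them.
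\item[(C)] Quasi-arithmetic Coxeter $d$-polytopes have finitely many fields of definition, finitely many ambient groups, and finitely many dihedral angles.
\end{itemize}
On the other hand,
\begin{itemize}
\item[(D)] for $3\le d\le9$ there are infinitely many pairwise incommensurable quasi-arithmetic Coxeter $d$-polytopes with one and the same ambient group. For $d=3,4,5$ they can be taken compact.
\end{itemize}
\end{thm}

The dimension of a Coxeter polytope is at most $995$ by Prokhorov~\cite{Pr}, and at most $81$ by Guo and Zheng~\cite{GZ}. So the finite sets in (A)--(C) can be taken independent of $d$.

\begin{remark}
Felikson and Tumarkin~\cite{FT} conjectured that compact Coxeter polytopes of dimension at least $4$ are all glued from finitely many \emph{essential} ones. The Main Theorem does not decide this conjecture: (A) and (B) are weaker, local forms of it. Nor do we bound the fields or the angles of arbitrary Coxeter polytopes. The bound on angles in (C) does extend to pseudo-arithmetic polytopes, see Theorem~\ref{ambient}.
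\end{remark}

Nikulin~\cite{N} and Agol, Belolipetsky, Storm and Whyte~\cite{ABSW} proved that maximal arithmetic reflection groups are finite in number; another proof is due to Fisher and Hurtado~\cite{FH}. Vinberg's quasi-arithmetic groups are obtained by dropping the integrality condition from the definition of an arithmetic group. In dimension $2$, Dotti and Kolpakov~\cite{DK} found quasi-arithmetic reflection groups over fields of unbounded degree. They also observed that, by~\cite{V3}, the cocompact ones have finitely many fields when $d\ge14$. Bogachev, Douba and Raimbault~\cite{BDR} showed that Makarov's polytopes~\cite{M} give infinitely many commensurability classes in dimensions $4$ and $5$, but their examples are not quasi-arithmetic. They point out that for no $d\ge3$ was it known whether quasi-arithmetic Coxeter polytopes form infinitely many classes.

An arithmetic group is determined up to commensurability by its ambient group. Thus (C) extends the finiteness of the number of arithmetic classes, for $d\ge4$, to the quasi-arithmetic setting, and (D) shows that the extension has to be stated for ambient groups. The proof of (C) uses no volume formula for arithmetic groups and no spectral estimate.

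\medskip

The proof is organized as follows. Fix a point inside the polytope and consider a facet whose hyperplane is almost as far from this point as possible. In Section~\ref{labels} we show that such a facet has a bounded number of neighbors and that the dihedral angles around it are bounded from below. Its dimension is at least $3$, so by Andreev's uniqueness theorem it has finitely many possible shapes. This gives (B) in Section~\ref{finite}. For (A) we prove that the same bounds hold on average, by comparing the volume of the polytope with the volumes of collars around its ridges. In Section~\ref{quasi} we derive (C) from (B) and construct the polytopes of (D). Sections~\ref{cox} and~\ref{tools} contain background and technical lemmas, and Section~\ref{essential} answers a part of a question from~\cite{FT}.

The use of an extremal face goes back to Nikulin; see Bogachev~\cite{Bog} for a recent version. Projection onto the farthest facet was applied to right-angled polytopes by Kolpakov~\cite{Ko}, and our count of neighbors is the smallest ball argument from the theory of ball packings~\cite{MTTV}. The Margulis lemma is applied to reflection groups in a similar spirit in~\cite{FH} and~\cite{BK}. The garlands of Section~\ref{quasi} are modeled on those of~\cite{M} and~\cite{BDR}.

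\section{Coxeter polytopes and their facets}\label{cox}

Our reference for the facts in this section is~\cite{V1}.

\subsection{Coxeter diagrams}
We realize $\H^d$ in the space $\R^{d,1}$. Let $P$ be a Coxeter $d$-polytope with facets $f_1,\dots,f_n$ and outer unit normals $e_1,\dots,e_n$. For $i\ne j$ we have
\begin{equation}\label{gap}
(e_i,e_j)=0\quad\text{or}\quad(e_i,e_j)\le-\tfrac12 .
\end{equation}
The facets $f_i$ and $f_j$ are \emph{neighbors} if they share a \emph{ridge}, that is, a face of codimension $2$. Then $(e_i,e_j)=-\cos(\pi/m)$, and $m$ is the \emph{label} of the ridge. Faces of positive dimension correspond to elliptic subdiagrams of the Coxeter diagram of $P$. The group generated by the reflections in the facets is denoted by $G_P$.

\subsection{Faces}
Every face of dimension at least $2$ is an acute-angled polytope of finite volume. The normals of such a polytope span its ambient space, and their Gram matrix is indecomposable. If a facet $f$ with normal $e$ makes the angle $\theta_j$ with its neighbor $f_j$, then the normal of $f\cap f_j$ in the hyperplane of $f$ is
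\begin{equation}\label{normal}
\nu_j=\frac{e_j+\cos\theta_j\,e}{\sin\theta_j}.
\end{equation}
An elliptic diagram of order $3$ containing a label $m\ge6$ is disconnected. So if a ridge $f_i\cap f_j$ has label at least $6$, its facets are cut out by facets of $P$ orthogonal to both $f_i$ and $f_j$. Such a ridge is itself a Coxeter polytope.

\begin{theorem}[Andreev \cite{An1,An2}]\label{andreev}
An acute-angled polytope of finite volume and dimension at least $3$ is determined up to isometry by its combinatorial type and its dihedral angles.
\end{theorem}

The \emph{height} of $f_i$ at a point $x\in\H^d$ is $h_i(x)=-(x,e_i)$. For $x\in P$ it is the hyperbolic sine of the distance from $x$ to the hyperplane of $f_i$. Fix an interior point $o$ of $P$ and put
\[
h_i=h_i(o)>0,\qquad H=\max_i h_i .
\]
The projection of $o$ to the hyperplane of $f_i$ is $q_i=(o+h_ie_i)/\sqrt{1+h_i^2}$. For $j\ne i$,
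\begin{equation}\label{proj}
h_j(q_i)=\frac{h_j-h_i(e_i,e_j)}{\sqrt{1+h_i^2}}>0 .
\end{equation}
Hence $q_i\in f_i$, and
\begin{equation}\label{near}
h_j(q_i)<1+h_j/h_i\qquad\text{for every neighbor $f_j$ of $f_i$.}
\end{equation}

\subsection{Fields and ambient groups}
Consider unit vectors whose diagram is connected and has signature $(d,1)$, for example the normals of $P$. The \emph{field} $K$ of the diagram is generated by the cyclic products $(e_{i_1},e_{i_2})(e_{i_2},e_{i_3})\cdots(e_{i_r},e_{i_1})$. Choose a node, say $e_1$. The $K$-span $V$ of the vectors
\[
(e_1,e_{i_1})(e_{i_1},e_{i_2})\cdots(e_{i_{r-1}},e_{i_r})\,e_{i_r}
\]
is a quadratic space of dimension $d+1$ over $K$, invariant under the reflections in the $e_i$. Another choice of node gives a similar space. For the diagram of $P$, the field $K$ is the adjoint trace field of $G_P$, and the $K$-group $\mathrm{PO}(V)$ is its \emph{ambient group} (see~\cite{V2} and~\cite{BDR}).

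The polytope is \emph{quasi-arithmetic} if $K$ is a totally real number field and the conjugate space $V^\sigma$ is definite for every non-identity embedding $\sigma$ of $K$. Emery and Mila~\cite{EM} introduced the wider class of \emph{pseudo-arithmetic} lattices in order to include hybrids of arithmetic ones. We use only the following property of that class:
\begin{itemize}
\item[(PA)] $K$ is a totally real number field, it is obtained from a subfield $k$ by adjoining square roots, and $V^\sigma$ is definite whenever $\sigma$ is not the identity on $k$.
\end{itemize}

\section{Technical tools}\label{tools}

From now on the dimension $d$ is fixed, and constants may depend on it. For a point $x$ of hyperbolic space and a vector $v$, put $\|v\|_x^2=(v,v)+2(v,x)^2$. This is a Euclidean norm, and $|(v,w)|\le\|v\|_x\|w\|_x$.

\begin{lemma}\label{count}
For every $B$ there is a number $N(B)$ such that, in a Coxeter polytope of dimension at most $d$, at most $N(B)$ facets have height at most $B$ at any given point of the polytope.
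\end{lemma}

\begin{proof}
Let $x$ be the point. The normals of these facets satisfy $\|e_i\|_x^2\le1+2B^2$, and $\|e_i-e_j\|_x^2\ge2-2(e_i,e_j)\ge2$ for $i\ne j$. So they form a separated subset of a fixed Euclidean ball.
\end{proof}

\begin{lemma}\label{margulis}
There is $\delta\in(0,1)$ with the following property. Let $x$ be a point of a Coxeter polytope whose dimension is between $2$ and $d$. Then each component of the diagram spanned by the facets of height less than $\delta$ at $x$ is elliptic, parabolic, or a single dotted edge. In particular, some facet has height at least $\delta$ at $x$.
\end{lemma}

\begin{proof}
The reflections in these facets move $x$ by less than $2\delta$. By the Margulis lemma, for small $\delta$ they generate a virtually abelian group. A Coxeter group is virtually abelian only if its irreducible factors are finite or affine. The diagram of the whole polytope is connected, indefinite and has at least three nodes, so it is not of this form.
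\end{proof}

The next lemma says that a thin wedge can be crossed only orthogonally.

\begin{lemma}\label{wedge}
Let $f_1,f_2$ be neighbors making the angle $\theta$, let $f_3$ be another facet, and let $x\in\H^d$. If
\[
\bigl(1+2h_3(x)^2\bigr)\bigl(\theta^2+2(h_1(x)+h_2(x))^2\bigr)<\tfrac14,
\]
then $e_3$ is orthogonal to both $e_1$ and $e_2$.
\end{lemma}

\begin{proof}
We have $(e_1+e_2,e_1+e_2)=2-2\cos\theta\le\theta^2$. So the left-hand side is at least $\|e_3\|_x^2\,\|e_1+e_2\|_x^2$, and $|(e_3,e_1)+(e_3,e_2)|<1/2$. Now apply~\eqref{gap}.
\end{proof}

Finally, we compare the number of facets with the volume. For arithmetic polytopes, a lower bound of this kind, with a constant depending on the degree of the field, is proved in~\cite{BK}.

\begin{lemma}\label{volume}
There are constants $c_1,c_2>0$ such that a Coxeter polytope $R$ of dimension $k$, $2\le k\le d$, with $n$ facets has at most $N(2)\,n$ ridges and satisfies
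\[
c_1n\le\Vol(R)\le c_2n .
\]
\end{lemma}

\begin{proof}
Order the facets by increasing height at an interior point. By~\eqref{near} and Lemma~\ref{count}, each facet has at most $N(2)$ earlier neighbors. This bounds the number of ridges.

It also shows that there are at most $2^{N(2)}n$ non-empty sets of pairwise neighboring facets, and hence at most that many edges. Each edge belongs to $2(k-1)!$ complete flags of faces, ideal vertices included. A barycentric subdivision in the Klein model has one simplex for each flag, and the volume of a hyperbolic simplex is bounded. The upper bound follows.

For $k=2$ the lower bound holds because the area is at least $\pi/42$ and at least $\pi(n-4)/2$. Let $k\ge3$. We claim that each facet $f$ contains a point at which all other facets have height at least $\delta$. The half-balls of radius $\frac12\operatorname{arcsinh}\delta$ centered at these points then lie in $R$ and have disjoint interiors, which finishes the proof.

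Let $e$ be the normal of $f$. The minimum of the heights of the other facets is a continuous function on $f$. It vanishes on the boundary of $f$ and tends to zero at the ideal vertices. So it attains its maximum $\eta>0$ at a relative interior point $x$. Let $I$ be the set of indices $j$ with $h_j(x)=\eta$, and suppose that $\eta<\delta$.

For a unit vector $v$ tangent to $f$ at $x$,
\[
h_j(x\cosh t+v\sinh t)=\eta\cosh t-(v,e_j)\sinh t\qquad(j\in I).
\]
By the maximality of $\eta$, no such $v$ has $(v,e_j)\le0$ for all $j\in I$. Therefore the projections of the $e_j$, $j\in I$, to the tangent space of $f$ span this space and satisfy a linear relation with positive coefficients:
\[
\sum_{j\in I}b_je_j+b\,e=\lambda x,\qquad b_j>0 .
\]
Taking products with $x$ and with $e$ gives $\lambda>0$ and $b\ge0$. It follows that $e$ and the $e_j$, $j\in I$, span $\R^{k,1}$.

By Lemma~\ref{margulis}, the diagram of these vectors has a component that is a dotted edge. Every other component is orthogonal to it, hence elliptic. Let $y$ be the part of the above sum belonging to an elliptic component. Then $y$ is the orthogonal projection of $\lambda x$ to the span of this component, so it has non-positive products with the vectors of the component. Thus $(y,y)\le0$, so $y=0$, and the component contains no $e_j$ with $j\in I$. The diagram therefore has at most three nodes. This contradicts $k+1\ge4$.
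\end{proof}

\section{Upper bounds for the labels}\label{labels}

In this section and the next, $d\ge4$, so ridges have dimension at least $2$. By the \emph{labels around a facet} $f$ we mean the labels of the ridges that either lie in $f$ or meet $f$ in a face of codimension $3$. By~\eqref{normal}, they determine the dihedral angles of $f$.

\subsection{Far facets}
We first show that two facets making a small angle are both relatively close to $o$.

\begin{lemma}\label{ridge}
If $f_1$ and $f_2$ are neighbors making an angle $\theta\le\pi/6$, then $h_1,h_2\le H\theta/\delta$.
\end{lemma}

\begin{proof}
Write $o=o'+o''$, where $o''$ lies in the span of $e_1,e_2$ and $o'$ is orthogonal to this span. Then
\[
(o'',o'')=\frac{h_1^2+h_2^2+2h_1h_2\cos\theta}{\sin^2\theta}\ge\frac{\max(h_1,h_2)^2}{\theta^2}.
\]
The ridge $f_1\cap f_2$ is a Coxeter polytope whose normals are some of the $e_j$. At the point $o'/\sqrt{1+(o'',o'')}$ its facets have the positive heights
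\[
\frac{h_j}{\sqrt{1+(o'',o'')}}\le\frac{H\theta}{\max(h_1,h_2)}.
\]
By Lemma~\ref{margulis}, one of these heights is at least $\delta$.
\end{proof}

\begin{lemma}\label{far}
For every $C\ge1$ there is $M(C)$ with the following property. If $h_i\ge H/C$, then $f_i$ has at most $N(C+1)$ neighbors, and all labels around $f_i$ are at most $M(C)$.
\end{lemma}

\begin{proof}
By~\eqref{near}, every neighbor of $f_i$ has height less than $C+1$ at $q_i$. Lemma~\ref{count} bounds their number.

If a ridge lying in $f_i$ has angle $\theta\le\pi/6$, then $\theta\ge\delta/C$ by Lemma~\ref{ridge}.

Now let $f_j\cap f_k$ be a ridge with angle $\theta\le\pi/6$ meeting $f_i$ in a face of codimension $3$. Then $e_j$ and $e_k$ are orthogonal to $e_i$. By~\eqref{proj} and Lemma~\ref{ridge},
\[
h_j(q_i),\ h_k(q_i)\le\frac{H\theta}{\delta h_i}\le\frac{C\theta}{\delta}.
\]
The Gram matrix of the polytope $f_i$ is indecomposable. So $f_i$ has a third neighbor $f_l$ such that $\nu_l$ is not orthogonal to both $\nu_j=e_j$ and $\nu_k=e_k$. By~\eqref{normal}, neither is $e_l$. Lemma~\ref{wedge} at the point $q_i$ gives
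\[
\bigl(1+2(C+1)^2\bigr)\bigl(1+8C^2/\delta^2\bigr)\,\theta^2\ge\tfrac14 ,
\]
which bounds $\theta$ from below.
\end{proof}

\subsection{Collars of ridges}
For a ridge $R$, denote by $m(R)$ its label and by $n(R)$ the number of its facets.

\begin{prop}\label{collar}
There is a constant $c_3$ such that, for every Coxeter $d$-polytope with $n$ facets,
\[
\sum_{R\,:\,m(R)\ge9}m(R)^{d-2}\,n(R)\le c_3\,n .
\]
\end{prop}

\begin{proof}
Let $R=f_1\cap f_2$ have angle $\theta=\pi/m$ with $m\ge9$, and define $\rho$ by $\sinh\rho=1/(4\theta)$. Consider the points lying in the half-spaces of $f_1$ and $f_2$, within distance $\rho$ of the subspace spanned by $R$, and projecting into $R$. Denote this set by $W_R$. On $W_R$ we have
\[
h_1(x)+h_2(x)\le\theta\sinh\rho=\tfrac14 .
\]

We check that $W_R\subset P$. If a facet is orthogonal to both $f_1$ and $f_2$, then its half-space contains $W_R$, because it contains $R$. The hyperplane of any other facet misses $W_R$ by Lemma~\ref{wedge}, since $\theta^2+\frac18<\frac14$. As $W_R$ is connected and contains $R$, it lies in that half-space too.

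In cylindrical coordinates around $R$,
\[
\Vol(W_R)=\theta\,\Vol(R)\,\frac{\cosh^{d-1}\rho-1}{d-1}\ge c\,m^{d-2}\,\Vol(R)
\]
for a constant $c>0$. By Lemma~\ref{count}, a point of $P$ lies in at most $N(1)^2$ of the sets $W_R$. Hence the sum of $m(R)^{d-2}\Vol(R)$ is at most a constant times $\Vol(P)$. It remains to apply Lemma~\ref{volume} to $P$ and to each $R$.
\end{proof}

\section{Finiteness of the number of stars}\label{finite}

\begin{lemma}\label{stars}
Given $N$ and $M$, the facets of Coxeter $d$-polytopes that have at most $N$ neighbors, and all labels around them at most $M$, have finitely many different stars.
\end{lemma}

\begin{proof}
Such a facet $f$ has finitely many possible combinatorial types and assignments of dihedral angles. Since $\dim f\ge3$, Theorem~\ref{andreev} leaves finitely many possibilities for the products $(\nu_j,\nu_k)$. The angles $\theta_j$ also belong to a finite set. By~\eqref{normal},
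\begin{equation}\label{gram}
(e_j,e_k)=\sin\theta_j\sin\theta_k\,(\nu_j,\nu_k)+\cos\theta_j\cos\theta_k ,
\end{equation}
so these data determine the star.
\end{proof}

\begin{theorem}\label{most}
For $d\ge4$ and $\varepsilon>0$ there is a finite set of diagrams containing the stars of at least $(1-\varepsilon)n$ facets of every Coxeter $d$-polytope with $n$ facets.
\end{theorem}

\begin{proof}
By Lemma~\ref{volume}, at most $2N(2)n/N$ facets have more than $N$ neighbors. The label of a ridge $R$ is a label around $2+n(R)\le2n(R)$ facets. So for $M\ge9$, Proposition~\ref{collar} shows that at most $2c_3n/M^{d-2}$ facets have a label greater than $M$ around them. Choose $N$ and $M$ so that both bounds are at most $\varepsilon n/2$, and apply Lemma~\ref{stars}.
\end{proof}

A star always has signature $(d,1)$. However, it is disconnected when the facet is orthogonal to all its neighbors, and then it does not determine the ambient group. In that case we use two stars.

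\begin{theorem}\label{list}
For $d\ge4$ there is a finite set $\mathcal L_d$ of connected diagrams of signature $(d,1)$ such that the diagram of every Coxeter $d$-polytope has a subdiagram belonging to $\mathcal L_d$.
\end{theorem}

\begin{proof}
First, if a facet $f$ is not orthogonal to all its neighbors, then its star is connected. Indeed, if $(\nu_j,\nu_k)\ne0$, then by~\eqref{gram} either $f_j$ and $f_k$ are joined in the diagram, or both are joined to $f$. The Gram matrix of $f$ is indecomposable, so all the neighbors lie in one component of the star. By assumption this component contains $f$.

Choose $f_1$ with $h_1=H$. By Lemmas~\ref{far} and~\ref{stars}, its star belongs to a finite set. If this star is connected, we are done.

Otherwise $f_1$ is orthogonal to all its neighbors, so it is a Coxeter polytope. By Lemma~\ref{margulis}, some neighbor $f_2$ has $h_2(q_1)\ge\delta$, and then $h_2\ge\delta H$ by~\eqref{proj}. By Lemma~\ref{far} with $C=1/\delta$, the star of $f_2$ also belongs to a finite set. If it is connected, we are done again.

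In the remaining case both $f_1$ and $f_2$ are orthogonal to all their neighbors. Let $\Sigma$ be the subdiagram spanned by the two stars. The neighbors of $f_1$ span a connected diagram containing $f_2$, and the neighbors of $f_2$ span a connected diagram containing $f_1$. These two diagrams share the facets that bound the ridge $f_1\cap f_2$. Hence $\Sigma$ is connected.

The normals of the shared facets, together with $e_1$ and $e_2$, belong to both stars and span $\R^{d,1}$. So $\Sigma$ is determined by the two stars and by the identification of their common nodes. This leaves finitely many possibilities.
\end{proof}

\begin{remark}
The finiteness statement in the Main Theorem of~\cite{FT} also follows. If a polytope has at most $n-d-2$ pairs of non-neighboring facets, then Lemma~\ref{volume} gives $\binom n2\le(N(2)+1)n$. So $n$ is bounded, Proposition~\ref{collar} bounds the labels, and Theorem~\ref{andreev} applies.
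\end{remark}

\section{Quasi-arithmetic polytopes}\label{quasi}

\subsection{Ambient groups}

\begin{theorem}\label{ambient}
Let $d\ge4$. Quasi-arithmetic Coxeter $d$-polytopes have finitely many fields and finitely many ambient groups. The labels of Coxeter $d$-polytopes satisfying {\rm(PA)}, and in particular those of quasi-arithmetic ones, are bounded.
\end{theorem}

\begin{proof}
Let $P$ satisfy (PA), and let $\Sigma_0\in\mathcal L_d$ be a subdiagram of its diagram. Let $K_0$ and $V_0$ be the field and the space of $\Sigma_0$. Construct $V_0$ and $V$ from the same node. Then $K_0\subset K$ and $V_0\subset V$, and comparing dimensions gives $V=V_0\otimes_{K_0}K$.

If an embedding $\sigma$ of $K$ is the identity on $K_0$, then $V^\sigma$ has signature $(d,1)$, so $\sigma$ is the identity on $k$. By Galois theory, $k\subset K_0$.

If $P$ is quasi-arithmetic, we may take $k=K$. Then $K=K_0$ and $V=V_0$. Since $\mathcal L_d$ is finite, the first statement follows.

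In general, $[k:\Q]\le D$, where $D$ is the largest degree of a number field occurring as the field of a diagram in $\mathcal L_d$. Let $m$ be a label of $P$. The cyclic product $\cos^2(\pi/m)$ lies in $K$, so $E=\Q(\cos(2\pi/m))\subset K$. The group $\mathrm{Gal}(Ek/k)$ has exponent at most $2$, and it is a subgroup of index at most $D$ in $\mathrm{Gal}(E/\Q)=(\Z/m\Z)^\times/\{\pm1\}$. Thus the exponent of $(\Z/m\Z)^\times$ is at most $4D$. This exponent tends to infinity with $m$, so $m$ is bounded.
\end{proof}

\subsection{Commensurability classes}
Two polytopes are \emph{commensurable} if their reflection groups are commensurable up to conjugation. We need two facts about lattices.

\begin{lemma}\label{envelope}
For each commensurability class of lattices in $\mathrm{Isom}(\H^d)$, $d\ge3$, there are finitely many lattices such that every reflection group in the class is conjugate into one of them.
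\end{lemma}

\begin{proof}
In a non-arithmetic class take the commensurator, which is a lattice by Margulis~\cite[Chapter~IX]{Mar}. In an arithmetic class use the finiteness of the number of conjugacy classes of maximal arithmetic reflection groups~\cite{N,ABSW}.
\end{proof}

\begin{lemma}\label{conj}
Let $\Delta$ be generated by reflections in finitely many vectors $a_i$ that span $\R^{d,1}$. Then only finitely many conjugates of a given lattice $\Lambda$ contain $\Delta$.
\end{lemma}

\begin{proof}
Fix a point $x$, and let $r$ bound its distances to the mirrors $a_i^\perp$. If $\Delta\subset g\Lambda g^{-1}$, then the hyperplanes $g^{-1}a_i^\perp$ are mirrors of $\Lambda$ passing within distance $r$ of $g^{-1}x$.

A point deep enough in a cusp of $\Lambda$ is moved by at most $2r$ only by elements fixing that cusp. The group $\Delta$ fixes no point at infinity, because the $a_i$ span. So, after multiplying $g$ by an element of $\Lambda$, we may assume that $g^{-1}x$ lies in a fixed compact set. The mirrors of $\Lambda$ form a locally finite family. Hence there are finitely many possibilities for the tuple $(g^{-1}a_i)$, and this tuple determines $g$.
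\end{proof}

\begin{theorem}\label{classes}
For $3\le d\le9$ there are infinitely many pairwise incommensurable quasi-arithmetic Coxeter $d$-polytopes with the same ambient group. For $d\le5$ they can be taken compact.
\end{theorem}

\begin{proof}
We glue copies of a twice truncated simplex, with a twist at one of the gluings. Put $\varphi=(1+\sqrt5)/2$.

\medskip\noindent{\bf Step 1: the simplex.}
Define a diagram $\Sigma$ of order $d+1$, with distinguished nodes $x,z,u,u'$, as follows. Edges whose label is not given are simple.
\begin{itemize}
\item $d=3$: the path $x,u,t,u'$ with labels $5,5,5$. Here $z=u'$.
\item $d=4$: the path $x,u,t,t',u'$ with labels $5,3,5,3$. Here $z=u'$. This is one of the simplices used in~\cite{M,BDR}.
\item $d=5$: the path $s,s',t$ with labels $5,3$, two nodes $u,u'$ joined to $t$, and a node $x$ joined to $u$. Here $z=u'$.
\item $6\le d\le9$: the diagram $\widetilde D_{d-2}$ with leaves $u,u'$ at one end and $v,v'$ at the other, a node $x$ joined to $u$, and a node $z$ joined to $v$.
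\end{itemize}
The diagrams $\Sigma\setminus x$ and $\Sigma\setminus z$ are diagrams of hyperbolic simplices of finite volume, and these simplices are compact for $d\le5$. For $d\le5$ all other subdiagrams of order $d$ are elliptic. For $d\ge6$, removing $u'$ or $v'$ leaves $E_d$ (or $\widetilde E_8$ if $d=9$), removing $u$ or $v$ leaves $A_1+E_{d-1}$ (where $E_5=D_5$), and removing an inner node of $\widetilde D_{d-2}$ leaves an elliptic diagram. In all cases $\Sigma\setminus u$ is elliptic and $\Sigma$ is indefinite, so $\Sigma$ has signature $(d,1)$.

Realize $\Sigma$ by vectors $a_i\in\R^{d,1}$ with $(a_i,a_i)=2$. Their products lie in the field $K$, where $K=\Q(\sqrt5)$ for $d\le5$ and $K=\Q$ for $d\ge6$. Let $V$ be their $K$-span. For $d=3,4,5$ the Gram determinant of the $a_i$ is
\[
6-9\varphi,\qquad 8-8\varphi,\qquad 3-5\varphi
\]
respectively. The Galois conjugates of these numbers are positive. The conjugate of the Gram matrix of the elliptic diagram $\Sigma\setminus u$ is positive definite, so the conjugate of $V$ is positive definite. Consequently every Coxeter polytope whose reflection group lies in $\mathrm O(V)$ and contains the reflections in all the $a_i$ is quasi-arithmetic, with ambient group $\mathrm{PO}(V)$.

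\medskip\noindent{\bf Step 2: the block.}
Let $w\in V$ satisfy $(w,a_x)=-1$ and be orthogonal to the other $a_i$. Define $w'$ in the same way using $z$. These two vectors are the vertices of the simplex lying outside the closure of $\H^d$. The hyperplanes $w^\perp$ and $w'^\perp$ cut the simplex in simplices $F$ and $F'$, with diagrams $\Sigma\setminus x$ and $\Sigma\setminus z$.

The projection of $a_x$ to $w^\perp$ has non-positive products with the normals of $F$. Since $F$ has finite volume, this projection is a future-directed vector that is not space-like. So $a_x^\perp$ does not cross $w^\perp$. The projection of $w'$ to $w^\perp$ represents a vertex of $F$, so it is a vector of the same kind. The equality $(w',a_x)=0$ then gives $(w,w')\le-\sqrt{(w,w)(w',w')}$. Thus the two cutting hyperplanes do not cross. In the same way, $a_z^\perp$ does not cross $w'^\perp$.

Cutting off the two vertices gives a Coxeter polytope $A$ of finite volume, which is compact for $d\le5$. Its facets $F$ and $F'$ are not neighbors, and each is orthogonal to all its neighbors. The reflections $r,r'$ in $F,F'$ belong to $\mathrm O(V)$. Let $\Delta$ be the group generated by the reflections $r_i$ in the vectors $a_i$.

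\medskip\noindent{\bf Step 3: the twist.}
The diagram $\Sigma\setminus x$ has an involution exchanging $u$ and $u'$. It exchanges $t$ and $t'$ when $d=4$, and fixes all other nodes. Let $\omega\in\mathrm O(V)$ fix $w$ and permute the $a_i$, $i\ne x$, accordingly. Then $\omega F=F$.

Put $\lambda=-(a_x,a_u)$. The vector $y=a_x-\omega a_x$ lies in $w^\perp$. It has product $-\lambda$ with $a_u$, product $\lambda$ with $a_{u'}$, and product zero with the other normals of $F$. Solving these equations gives
\[
y=-\tfrac\lambda2(a_u-a_{u'})\quad(d\ne4),\qquad
y=-\frac{\varphi\bigl((2+\varphi)(a_u-a_{u'})+a_t-a_{t'}\bigr)}{3+2\varphi}\quad(d=4).
\]
Therefore $(a_x,\omega a_x)=2-\frac12(y,y)$ equals
\[
\frac{3-\varphi}2\quad(d=3),\qquad\frac3{3+2\varphi}\quad(d=4),\qquad\frac32\quad(d\ge5).
\]
Each of these numbers lies strictly between $0$ and $2$. None is an algebraic integer: the first two have norms $5/4$ and $9/11$. So the mirrors of $a_x$ and $\omega a_x$ meet at an angle that is not a rational multiple of $\pi$. Hence
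\begin{equation}\label{dense}
r_x\ \text{and}\ \omega r_x\omega^{-1}\ \text{generate a non-discrete group.}
\end{equation}

\medskip\noindent{\bf Step 4: the garlands.}
Put $\tau=r'r$. For $l\ge1$ let $P_l$ be the union of
\[
r\omega A,\quad A,\quad\tau rA,\quad\tau A,\quad\tau^2rA,\quad\tau^2A,\quad\dots,\quad\tau^lrA,\quad\tau^lA .
\]
Consecutive members share a facet that is orthogonal to all its neighbors, and the two gluing facets of a member are not neighbors. So $P_l$ is a Coxeter polytope of finite volume, compact for $d\le5$. By Step~1, it is quasi-arithmetic with ambient group $\mathrm{PO}(V)$.

Let $\Delta^+$ be the group generated by $\Delta$ and $r\Delta r$. The group $G_{P_l}$ contains $\Delta$, the reflection $r\omega r_x\omega^{-1}r$, and the groups $\tau^j\Delta^+\tau^{-j}$ for $1\le j\le l$.

Suppose that infinitely many $P_l$ are commensurable. By Lemmas~\ref{envelope} and~\ref{conj}, a single lattice $\Lambda$ contains infinitely many of the groups $G_{P_l}$. Then
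\[
\Delta^+\subset\tau^{-j}\Lambda\tau^j\qquad\text{for all }j\ge1 .
\]
By Lemma~\ref{conj}, two of these conjugates coincide. So $\tau^{-j}\Lambda\tau^j=\Lambda$ for some $j\ge1$, and $\Delta^+\subset\Lambda$. Thus $\Lambda$ contains both $rr_xr$ and $r\omega r_x\omega^{-1}r$, which contradicts~\eqref{dense}.

Each commensurability class therefore contains only finitely many $P_l$, and the theorem follows.
\end{proof}

\section{Essential polytopes}\label{essential}

A Coxeter polytope $P$ is \emph{essential}~\cite{FT} if $G_P$ is not contained in a larger discrete reflection group and no hyperplane cuts $P$ into two Coxeter polytopes. Felikson and Tumarkin decided which of the compact polytopes of dimension at least $4$ known to them are essential, with two exceptions that they left as a question. One of these is Bugaenko's $6$-polytope with $34$ facets~\cite{Bu,All}. Its group is generated by all the reflections preserving the lattice $L=\Z[\sqrt2]^7$ with the form
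\[
-\epsilon x_0^2+x_1^2+\dots+x_6^2,\qquad\epsilon=1+\sqrt2 .
\]

\begin{prop}
Bugaenko's $6$-polytope with $34$ facets is not essential.
\end{prop}

\begin{proof}
Since $(a+b\sqrt2)^2\equiv a\pmod2$ for integers $a,b$, the vectors $x\in L$ with $(x,x)\in2\Z[\sqrt2]$ form the sublattice
\[
L_0=\{x\in L:\ x_0\equiv0,\ \ x_1+\dots+x_6\equiv0\pmod{\sqrt2}\}.
\]
Every isometry of $L$ preserves $L_0$, and the isometry group of $L_0$ acts discretely on $\H^6$.

Take $v=(\sqrt2\,\epsilon,\epsilon,\epsilon,\epsilon,\epsilon,\epsilon,\epsilon)\in L_0$. Then $(v,v)=2\epsilon^2(3-\epsilon)=2\sqrt2\,\epsilon$, so the reflection in $v$ is
\[
x\longmapsto x-\frac{(x,v)}{\sqrt2\,\epsilon}\,v .
\]
For $x\in L_0$ the product $(x,v)$ is divisible by $\sqrt2$, so this reflection preserves $L_0$. It does not preserve $L$: it subtracts the non-integral vector $v/\sqrt2$ from $(0,1,0,0,0,0,0)$. Hence the reflection group of $L_0$ strictly contains that of $L$.
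\end{proof}

Parts (C) and (D) of the Main Theorem leave the following cases open.

\begin{question}
Do quasi-arithmetic Coxeter $3$-polytopes have finitely many ambient groups? Are there infinitely many commensurability classes of compact quasi-arithmetic Coxeter $6$-polytopes?
\end{question}

\end{document}
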